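\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Existence of solutions to the Muskat equation\\ in the turnover regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which smooth interfaces launch a smooth solution of the two-dimensional Muskat problem when the Rayleigh--Taylor coefficient changes sign. The densities and viscosities are arbitrary, and the turnover points satisfy a generic nondegeneracy condition. At certain turnover points the interface must continue analytically to a parabolic horn, and we find the sharp opening of this horn. The proof shows that the problem is equivalent to an ordinary differential equation for pairs of particles. The same equation gives unsteady bubbles without surface tension that exist for all time and converge to a circle.
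\end{abstract}

\section{Introduction}
Two incompressible fluids with densities $\rho_\pm$ and viscosities $\mu_\pm>0$ fill the regions $D_\pm(t)$ on either side of a curve $\Gamma_t$ in a porous medium. Each obeys Darcy's law,
\[
\mu_\pm u_\pm=-\nabla P_\pm-(0,g\rho_\pm),\qquad \nabla\cdot u_\pm=0 .
\]
The pressure and the normal velocity are continuous across $\Gamma_t$, and $\Gamma_t$ moves with the fluid. This is the Muskat problem \cite{Mus}.

We identify vectors with complex numbers and, except for bubbles, work on the cylinder $\Z=\mathbb C/2\pi\mathbb Z$. An \emph{interface} is a $C^\infty$ embedded closed curve $\Gamma$ going once around $\Z$. It need not be a graph. The region $D_+$ lies above it, $\tau$ is the unit tangent, and $n=i\tau$ points into $D_+$. Put
\[
A=\frac{\mu_--\mu_+}{\mu_-+\mu_+}\in(-1,1),\qquad \kappa=\frac{g(\rho_--\rho_+)}{\mu_-+\mu_+}.
\]
A \emph{potential flow} is a pair $(u_+,u_-)$ such that $\overline{u_\pm}$ is holomorphic in $D_\pm$, smooth up to $\Gamma$, and zero at infinity. The \emph{velocity} of $\Gamma$ is the potential flow with
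\begin{equation}\label{jump}
(u_+-u_-)\cdot n=0,\qquad \big((1-A)u_+-(1+A)u_-\big)\cdot\tau=2\kappa\tau_2\qquad\text{on }\Gamma .
\end{equation}
This standard transmission problem has a unique solution, which depends smoothly on $\Gamma$. A \emph{solution} of the Muskat problem is a family of interfaces, $C^\infty$ in space and time, with normal velocity $u_\pm\cdot n$.

The Rayleigh--Taylor coefficient and the mean velocity are the functions on $\Gamma$ given by
\[
\sigma=A\,u_\pm\cdot n+\kappa n_2,\qquad v=\tfrac12\big((1-A)u_++(1+A)u_-\big).
\]
The equation is parabolic when $\sigma>0$ and backward parabolic when $\sigma<0$. We are concerned with the turnover regime, in which $\sigma$ changes sign. We call the zeros of $\sigma$ \emph{turnover points}. For equal viscosities and different densities they are the points with a vertical tangent.

For equal viscosities, a real analytic interface always launches a solution \cite{CCFGL}. In the other direction, Shi \cite{S1} proved that a sufficiently smooth solution on an open time interval is analytic away from the turnover points. Under a generic assumption, Shi \cite{S2} then showed that near a turnover point $\alpha=0$ the parametrization continues to a region $|\Im\alpha|\le\epsilon(\Re\alpha)^2$, for some small $\epsilon$. That paper asks for which initial curves in the turnover regime a solution exists. We answer this question.

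Let $\dot\sigma$ be the rate of change of $\sigma$ when the points of $\Gamma$ move with velocity $v$. Like $\sigma$, it is computed from $\Gamma$ alone. A turnover point is \emph{stabilizing} if $\dot\sigma>0$ and \emph{destabilizing} if $\dot\sigma<0$. The interface is \emph{nondegenerate} if every turnover point is of one of these two kinds. For $A=0$ and simple zeros of $\sigma$, this is the generic assumption of \cite{S2}.

We say that $\bar z$ \emph{continues to height $h$} over an open set $U\subset\Gamma$ if there is a function $S$, holomorphic in
\[
\{z-y\,n(z):\ z\in U,\ 0<y<h(z)\},
\]
with $S-z$ bounded and with continuous boundary values $\bar z$ at the points of $U$ where $h>0$. Write $\sigma_-=\max(-\sigma,0)$. For $\lambda>0$ consider the following condition.
\begin{itemize}
\item[$(H_\lambda)$] The interface is real analytic at every point where $\sigma<0$ and at every destabilizing point. Over some neighborhood of the stabilizing points, $\bar z$ continues to height
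\[
\lambda\,\frac{\sigma_-^2}{2\dot\sigma}.
\]
\end{itemize}
Our main result says that the threshold for existence is $\lambda=1$.

\begin{theorem}\label{main}
Let $\Gamma_0$ be a nondegenerate interface.
\begin{itemize}
\item[(a)] If $(H_\lambda)$ holds for some $\lambda>1$, there is a solution starting from $\Gamma_0$ on some interval $[0,T]$.
\item[(b)] If there is such a solution, then $(H_\lambda)$ holds for every $\lambda<1$.
\item[(c)] Any two such solutions agree for small $t$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{two}
Consider the following condition: $\Gamma_0$ is analytic except possibly at the stabilizing points, and near those points $\bar z$ continues to height $\lambda\sigma^2/(2\dot\sigma)$. A nondegenerate $\Gamma_0$ launches a solution on an open interval about $t=0$ if this holds for some $\lambda>1$, and only if it holds for every $\lambda<1$.
\end{corollary}

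For $A=0$ one has $\dot\sigma=\kappa\,\partial_sv_1$ at a turnover point, where $s$ is arclength. If the curvature there is $\mathsf k\neq0$, the critical horn is bounded to leading order by the parabola $y=\kappa\mathsf k^2s^2/(2\partial_sv_1)$.

Theorem \ref{main} comes from an exact criterion, which also covers the borderline case. A \emph{reflection} of $\Gamma_0$ is a $C^\infty$ diffeomorphism $R:\overline{D_-}\to\overline{D_+}$ that fixes each point of $\Gamma_0$ and has the following properties. With
\[
S=\bar R,\qquad \omega=\bar\partial S,
\]
the function $S-z$ is bounded, and $\omega$ has compact support and vanishes to infinite order on $\Gamma_0$. Every interface has reflections. Let $L\subset D_-$ be the open set where $\omega$ does not vanish to infinite order. To each $\ell\in L$ we attach two particles, which start at $p=\ell$ and $q=R(\ell)$ and move by
\begin{equation}\label{ode}
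\dot p=(1-A)\,u_+(q)-i\kappa,\qquad \dot q=(1+A)\,u_-(p)+i\kappa .
\end{equation}
The fields are generated by the particles:
\begin{equation}\label{blob}
\begin{aligned}
\overline{u_+(z)}&=-\frac1\pi\int_L k_{r(\ell)}\big(z-p(\ell)\big)\,\big(Au_+(q(\ell))+i\kappa\big)\,\omega(\ell)\,d^2\ell,\\
\overline{u_-(z)}&=-\frac1\pi\int_L k_{r(\ell)}\big(z-q(\ell)\big)\,\big(Au_-(p(\ell))+i\kappa\big)\,\overline{\omega(\ell)}\,d^2\ell .
\end{aligned}
\end{equation}
Here $k_r$ is the kernel $k(z)=1/(4\sin^2\frac z2)$ cut off inside the disc of radius $r$. The radius $r(\ell)$, defined in \eqref{radius}, is comparable to $\dist(\ell,\partial L)$.

Whatever the sign of $\sigma$, this system is an ordinary differential equation in a Banach space. In Section \ref{spairs} we solve it on an interval $[0,T_0]$ depending on $R$. Let $\Gamma_t^R$ be the image of $\Gamma_0$ under the flow of $u_+$. For $0<T\le T_0$, we call $R$ \emph{collision free} on $[0,T]$ if no particle lies on $\Gamma^R_t$ at any time $t\le T$.

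\begin{theorem}\label{exact}
Let $\Gamma_0$ be an interface.
\begin{itemize}
\item[(a)] If $R$ is collision free on $[0,T]$, then $\Gamma_t^R$ solves the Muskat problem on $[0,T]$.
\item[(b)] If $\Gamma_0$ is nondegenerate, every solution starting from $\Gamma_0$ is of this form for small $t$.
\end{itemize}
Thus a nondegenerate interface launches a solution if and only if it has a collision free reflection.
\end{theorem}

Part (a) needs no assumption on the turnover points. We do not know whether (b) holds without one.

The particles also give global solutions. Work in the plane, let $D_-$ be bounded, and let $\kappa>0$. Since $\oint\sigma\,ds=0$, such a bubble has turnover points at all times. The unit disc sinks with velocity $-i\kappa$ and sweeps out the region
\[
\mathcal U=\{\zeta-is:\ |\zeta|\le1,\ s\ge0\}.
\]

\begin{theorem}\label{bubble}
Let $\varphi$ be holomorphic in a neighborhood of $\mathcal U\cup\{\infty\}$ in the Riemann sphere. For all small $\varepsilon>0$, the curve $\Gamma_0=\{\zeta+\varepsilon\varphi(\zeta):|\zeta|=1\}$ launches a solution on $[0,\infty)$. As $t\to\infty$, the curve $\Gamma_t+i\kappa t$ converges to a circle in the Hausdorff distance.
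\end{theorem}

By Runge's theorem, such $\varphi$ are dense among the functions holomorphic near the closed disc. Some restriction on the data is needed, because every ellipse translates steadily.

\subsection{Background}
In the stable regime the Cauchy problem is well understood locally in time; see for instance \cite{Amb,CG,CCG,AN}. When $\sigma<0$ it is ill-posed in Sobolev spaces \cite{SCH,CG}. Stable solutions become analytic and can then turn over \cite{CCFGL}. Afterwards they can lose smoothness \cite{CCFG} or become stable again \cite{CGZ}. These constructions rely on analyticity near the turnover points. For general smooth data in the turnover regime there are weak solutions with a mixing zone in place of a sharp interface \cite{CFM}. The closest results to ours are the necessary conditions of \cite{S1,S2}, which are proved there under finite smoothness assumptions.

With surface tension, nearly round Muskat bubbles exist globally \cite{GGPS,GGHPS}. Without it, exact solutions for a bubble of inviscid fluid show that one steady shape is selected as $t\to\infty$ \cite{VM,KMV}. Theorem \ref{bubble} proves a statement of this kind for two viscous fluids.

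Several of our tools have a history. The function $S$ is a smooth substitute for the Schwarz function, which was used for the two-phase problem in \cite{How,Cr,ASN}. Tanveer \cite{Tan} and Baker, Siegel and Tanveer \cite{BST} treated the ill-posed one-phase problem by embedding it in a well-posed problem in the complex plane. Moving complex singularities are used for the Muskat problem in \cite{SCH}. Lemma \ref{consistent} is a relative of the constancy on fibers of Baouendi and Treves \cite{BT} and of its nonlinear version in \cite{Met}. The cutoff of the kernel is borrowed from vortex blob methods \cite{Ch}.

\subsection{The outline of the proof of Theorems \ref{main} and \ref{exact}}
In the variables $(p,\bar q)$, the vector field \eqref{ode} of a Muskat solution is holomorphic and divergence free. When $p=q\in\Gamma_t$, the conditions \eqref{jump} give
\begin{equation}\label{diag}
\dot p=v-\sigma n,\qquad \dot q=v+\sigma n .
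\end{equation}
So pairs leave the interface where it is stable and run into it where it is unstable. The flow carries the graph of a reflection and conserves $\omega\,d^2\ell$. Since $\omega$ vanishes on the interface, it must vanish initially on every pair that will reach the interface. A pair at depth $y_0$ has depth about $y_0+\sigma t+\dot\sigma t^2/2$ at time $t$, and this explains the height $\sigma_-^2/(2\dot\sigma)$.

In Section \ref{srefl} we express the velocity through a reflection. In Section \ref{spairs} we solve the particle system.

In Section \ref{sexist} we prove Theorem \ref{exact}(a). If the particles keep a positive distance from the curve, everything is analytic in time. It is then enough to check \eqref{jump} to infinite order at $t=0$, which we do with a circulation theorem. The general case follows by a quasiconformal approximation.

In Sections \ref{sanal} and \ref{suniq} we start from a solution and build its reflection. The main point is that a pair which leaves the interface and comes back must come back with $p=q$.

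In Section \ref{sthr} we compute the threshold, and in Section \ref{sbub} we treat bubbles.

\begin{rem}
The cutoff in \eqref{blob} removes the loss of derivatives. Unlike the cutoff in a numerical method, it causes no error. In the absence of collisions, $u_\pm$ is only ever evaluated outside the discs where its kernel was changed.
\end{rem}

\section{Notation}
\begin{itemize}
\item[] \emph{Flat}: vanishing to infinite order. If $f=0$ on a curve and $\bar\partial f$ is flat there, then $f$ is flat there.
\item[] $O(\delta^\infty)$: bounded by $C_N\delta^N$ for every $N$.
\item[] $y(z,t)$: the signed distance to $\Gamma_t$, positive in $D_-(t)$. We call it the depth, and put $y_+=\max(y,0)$. Points near $\Gamma_0$ are written $z-y\,n(z)$ with $z\in\Gamma_0$.
\item[] \emph{The region above $h$}: the side of the curve $y=h(z)$ that contains $+i\infty$.
\item[] $k_r(z)=\chi_0(|z|/r)k(z)$: here $|z|$ is the distance to $0$ in $\Z$, and $\chi_0$ is smooth, with $\chi_0=0$ on $[0,\frac12]$ and $\chi_0=1$ on $[1,\infty)$.
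\item[] $w=\bar q$: pairs $(p,w)$ are taken modulo $(2\pi,2\pi)$, so that $p-w$ is a complex number.
\item[] $\mathcal W=\{(p,w):p\in D_-,\ \bar w\in D_+\}$: we regard $\Gamma$ as the loop $(z,\bar z)$ in its boundary.
\item[] $a(w,t)=(1-A)u_+(\bar w,t)-i\kappa$ and $b(p,t)=(1+A)\overline{u_-(p,t)}-i\kappa$: with these, \eqref{ode} reads $\dot p=a$, $\dot w=b$. For a potential flow, both are holomorphic in $\mathcal W$.
\end{itemize}

\section{The reflection and the velocity}\label{srefl}
For a holomorphic form $\alpha=\alpha_1dp+\alpha_2dw$ put $c_\alpha=\partial_p\alpha_2-\partial_w\alpha_1$, so that $d\alpha=c_\alpha\,dp\wedge dw$. For a finite complex measure $m$ carried by a bounded subset of $\mathcal W$, put
\[
\Q(\alpha)=\oint_\Gamma\alpha-2i\int c_\alpha\,dm .
\]
The \emph{measure of a reflection} is the image of $\omega\,d^2\ell$ under $\ell\mapsto(\ell,S(\ell))$.

\begin{lemma}\label{stokes}
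Let $m$ be the measure of a reflection. Let $\alpha$ be holomorphic in $\mathcal W$ and smooth on its closure, with coefficients tending to zero at infinity along the graph of $S$. Then $\Q(\alpha)=0$.
\end{lemma}
\begin{proof}
Apply Stokes' theorem on the graph of $S$. There $dp\wedge dw=-2i\omega\,d^2\ell$, and the oriented boundary is $-\Gamma$. Near infinity $S-z$ is bounded and holomorphic, so $\partial S$ is bounded and infinity contributes nothing.
\end{proof}

For a potential flow write $\overline{u_\pm}=W_\pm'$, with $W_\pm=\phi_\pm+i\psi_\pm$ bounded and periodic. On $\Gamma$ define
\[
e_1=\psi_+-\psi_-,\qquad e_2=(1-A)\phi_+-(1+A)\phi_--2\kappa\Im z,\qquad E_\pm=e_2+i(1\pm A)e_1 .
\]
The conditions \eqref{jump} say that $e_1$ and $e_2$ are constant. The function
\[
J(p,w)=A\big(W_-(p)+\overline{W_+(\bar w)}\big)-i\kappa(p-w)
\]
is holomorphic in $\mathcal W$, and on $\Gamma$
\begin{equation}\label{JE}
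J=W_+-W_--E_+,\qquad \bar J=W_+-W_--E_- .
\end{equation}
We use the test forms
\[
\alpha_z^+=J\,k(p-z)\,dp\quad(z\in D_+),\qquad \alpha_z^-=J\,k(w-\bar z)\,dw\quad(z\in D_-).
\]
Without the cutoff, the equations \eqref{blob} read
\begin{equation}\label{field}
\begin{aligned}
\overline{u_+(z)}&=-\frac1\pi\int k(z-p)\big(Au_+(q)+i\kappa\big)\,dm&&(z\in D_+),\\
\overline{u_-(z)}&=-\frac1\pi\int k(z-q)\big(Au_-(p)+i\kappa\big)\,d\bar m&&(z\in D_-).
\end{aligned}
\end{equation}

\begin{lemma}\label{fields}
\begin{itemize}
\item[(a)] A potential flow satisfies \eqref{field} if and only if
\[
\oint_\Gamma E_+k(p-z)\,dp=-\Q(\alpha_z^+)\quad(z\in D_+),\qquad
\oint_\Gamma E_-k(p-z)\,dp=-\overline{\Q(\alpha_z^-)}\quad(z\in D_-).
\]
\item[(b)] Let $e_1,e_2$ be any smooth real functions on $\Gamma$. If both left sides in (a) vanish identically, then $e_1$ and $e_2$ are constant.
\item[(c)] If $m$ is the measure of a reflection, a potential flow satisfies \eqref{field} if and only if it is the velocity of $\Gamma$.
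\end{itemize}
\end{lemma}
\begin{proof}
By Cauchy's formula, $\oint_\Gamma(W_+-W_-)k(p-z)\,dp=2\pi i\,W_\pm'(z)$ for $z\in D_\pm$. Also $\partial_wJ=Au_+(q)+i\kappa$ and $\overline{\partial_pJ}=Au_-(p)+i\kappa$. So \eqref{JE} gives
\begin{align*}
\Q(\alpha_z^+)+\oint_\Gamma E_+k(p-z)\,dp&=2\pi i\,W_+'(z)+2i\int k(z-p)\big(Au_+(q)+i\kappa\big)\,dm,\\
\overline{\Q(\alpha_z^-)}+\oint_\Gamma E_-k(p-z)\,dp&=2\pi i\,W_-'(z)+2i\int k(z-q)\big(Au_-(p)+i\kappa\big)\,d\bar m .
\end{align*}
This proves (a).

In (b), the periodic Cauchy integral of $E_\pm$ is constant in $D_\pm$. By the Plemelj formula, $E_+$ is the trace of a bounded holomorphic function in $D_-$, and $E_-$ is the trace of one in $D_+$. Green's formula gives
\[
(1+A)\oint_\Gamma e_2\,de_1=-\int_{D_-}|E_+'|^2,\qquad (1-A)\oint_\Gamma e_2\,de_1=\int_{D_+}|E_-'|^2 .
\]
Since $|A|<1$, both right sides vanish. Part (c) follows from (a), (b) and Lemma \ref{stokes}, because $\oint_\Gamma k(p-z)\,dp=0$.
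\end{proof}

\section{The equation for the pairs}\label{spairs}
\subsection{The Picard theorem}
Fix a reflection $R$ of $\Gamma_0$, and put
\begin{equation}\label{radius}
r(\ell)=\tfrac18\min\big\{1,\ \dist(\ell,\partial L),\ \dist(R(\ell),\partial R(L))\big\}.
\end{equation}
Extended by zero, this function is Lipschitz, and on $L$ it is comparable to $\dist(\ell,\partial L)$. Since $\omega$ is flat on $\partial L$,
\begin{equation}\label{flat}
|\nabla^j\omega|\le C_{j,N}\,r^N\qquad\text{for all }j,N .
\end{equation}

\begin{lemma}\label{picard}
For some $T_0>0$, the system \eqref{ode}, \eqref{blob} has a unique solution $(p,q)\in C^1([0,T_0];C_b(L)^2)$. At each time \eqref{blob} determines $u_\pm$ uniquely. These fields are smooth on $\Z\times[0,T_0]$, with bounded derivatives.

Keep $r$ fixed, change the initial positions by $O(\delta^\infty)$ in $C_b(L)$, and change $\omega$ by $O(\delta^\infty)$ in each norm $\int r^{-j}|\cdot|$. For small $\delta$ the same conclusions hold on $[0,T_0]$. The positions, the fields and each derivative of the fields change by $O(\delta^\infty)$.
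\end{lemma}
\begin{proof}
Regard $V_+=u_+\circ q$ and $V_-=u_-\circ p$ as unknowns in $C_b(L)$. We have $|\nabla^jk_r|\le C_jr^{-2-j}$. By \eqref{flat}, the right sides of \eqref{blob} belong to $C_b^j(\Z)$ for every $j$. They depend smoothly on $(p,q,V_+,V_-)$, and real-linearly on $\omega$, with bounds involving only the norms $\int r^{-j}|\omega|$.

Evaluating at $z=q(\ell)$ and $z=p(\ell)$ gives an equation $(I-\mathcal K)(V_+,V_-)=G$. Here $\mathcal K$ and $G$ depend smoothly on $(p,q)$. The operator $\mathcal K$ is real-linear, and it is compact by the Arzel\`a--Ascoli theorem.

In the initial configuration, $B(p,r)\subset D_-$ and $B(q,r)\subset D_+$. So an element of the kernel of $I-\mathcal K$ generates a potential flow that satisfies \eqref{field} with $\kappa=0$. By Lemma \ref{fields}(c), this flow is the velocity for $\kappa=0$, which is zero. Hence $I-\mathcal K$ is invertible in the initial configuration, and therefore near it. There \eqref{ode} is a smooth ordinary differential equation in $C_b(L)^2$. All the claims follow from the Picard theorem with parameters.
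\end{proof}

\subsection{The distance to the interface}
The pair $(p,q)(\ell,t)$ is the image of $(\ell,R(\ell))$ under the flow of a smooth vector field. This defines it, smoothly, for all $\ell\in\overline{D_-}$. We decrease $T_0$ so that, for $\ell\in L$,
\begin{equation}\label{near}
\text{the maps }\ell\mapsto p\text{ and }R(\ell)\mapsto q\text{ have differentials within }\tfrac12\text{ of the identity.}
\end{equation}

\begin{lemma}\label{balls}
Let $\Gamma_t$ be a smooth family of interfaces. Let $(p,q)$ be any smooth motion that starts from $(\ell,R(\ell))$ and satisfies \eqref{near}. If no particle with $\ell\in L$ ever lies on $\Gamma_t$, then
\[
B(p,4r(\ell))\subset D_-(t),\qquad B(q,4r(\ell))\subset D_+(t).
\]
\end{lemma}
\begin{proof}
By continuity in time, $p(L,t)\subset D_-(t)$. The disc $B(\ell,8r)$ lies in $L$, and by \eqref{near} its image contains $B(p,4r)$. The same argument applies to $q$.
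\end{proof}

\begin{lemma}\label{depth}
Let $\Gamma_t$ be a solution. Let pairs move by any smooth vector field that agrees with \eqref{diag} when $p=q\in\Gamma_t$. Let $Y$ be either $y(p,t)$ or $-y(q,t)$. At points where $p=q\in\Gamma_t$, the derivatives of $Y$ along trajectories satisfy
\[
\dot Y=\sigma,\qquad \ddot Y=\dot\sigma+O(|\sigma|).
\]
The constant depends only on bounds for the curves and the vector field.
\end{lemma}
\begin{proof}
Let $M=\{(z,z,t):z\in\Gamma_t\}$. On $M$, the derivative along trajectories is the sum of the derivatives in the directions $(v,v,1)$ and $\sigma(-n,n,0)$. The first direction is tangent to $M$. Applying this to $Y$, which vanishes on $M$, gives $\dot Y=\sigma$ on $M$. Applying it to the smooth function $\dot Y$ gives the second formula.
\end{proof}

\section{The existence}\label{sexist}
\subsection{Particles at a positive distance from the interface}
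\begin{proposition}\label{separated}
Let $R$ be a reflection whose weight $\omega$ is supported in a compact set $L_0\subset D_-$. Let $(p,q)\in C^1([0,T];C(L_0)^2)$ solve \eqref{ode}, \eqref{blob} with $k$ in place of $k_r$. Assume that \eqref{blob} is uniquely solvable at each time. Let $\Gamma_t$ be transported by $u_+$, and assume that $p\in D_-(t)$ and $q\in D_+(t)$ throughout. Then $\Gamma_t$ is a solution with velocity $u_\pm$.
\end{proposition}
\begin{proof}
The compact sets $p(L_0,t)$ and $q(L_0,t)$ are disjoint. So the equation in $C(L_0)^2$ is real analytic near the trajectory, and the trajectory is real analytic in $t$. Hence $u_\pm$ is real analytic in $(z,t)$ near the curve. Parametrize $\Gamma_t$ by $z(\theta,t)$, with $\partial_tz=u_+$. For each $\theta$, the functions $\partial_\theta e_1$ and $\partial_\theta e_2$ are then real analytic on $[0,T]$. It suffices to show that they are flat at $t=0$.

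Let $m_t$ be the image of $\omega\,d^2\ell$ under $(p,\bar q)$, and let $\Q_t$ be built from $\Gamma_t$ and $m_t$. For a time-dependent holomorphic form put
\[
\mathcal L\alpha=\partial_t\alpha+c_\alpha\,(a\,dw-b\,dp).
\]
Since $\partial_pa=\partial_wb=0$, we have $c_{\mathcal L\alpha}=(\partial_t+a\partial_p+b\partial_w)c_\alpha$. Therefore
\[
\frac{d}{dt}\int c_\alpha\,dm_t=\int c_{\mathcal L\alpha}\,dm_t .
\]
The loop $\Gamma_t$ moves with velocity $(u_+,\overline{u_+})$, so
\[
\frac d{dt}\oint_{\Gamma_t}\alpha=\oint_{\Gamma_t}\partial_t\alpha+c_\alpha\,(u_+\,dw-\overline{u_+}\,dp).
\]
Along $\Gamma_t$, \eqref{JE} gives
\[
(u_+-a)\,d\bar z-(\overline{u_+}-b)\,dz
=-d\big(W_+-A\overline{W_+}-(1+A)W_-+i\kappa(z-\bar z)\big)=-dE_+ .
\]
We obtain the circulation formula
\begin{equation}\label{kelvin}
\frac d{dt}\Q_t(\alpha)=\Q_t(\mathcal L\alpha)-\oint_{\Gamma_t}c_\alpha\,dE_+ .
\end{equation}

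Suppose that $\partial_\theta e_1$ and $\partial_\theta e_2$ are $O(t^j)$. This is trivially true for $j=0$. Fix $z\in D_\pm(0)$. The forms $\mathcal L^l\alpha_z^\pm$, $l\ge0$, are defined for small $t$. Each of their terms contains $k$ or one of its derivatives, multiplied by factors that are bounded on the graph of $S$. So Lemma \ref{stokes} gives $\Q_0(\mathcal L^l\alpha_z^\pm)=0$. Using \eqref{kelvin} $j+1$ times, we get $\Q_t(\alpha_z^\pm)=O(t^{j+1})$. By Lemma \ref{fields}(a),
\[
\oint_{\Gamma_t}E_\pm\,k(p-z)\,dp=O(t^{j+1}).
\]
Subtract from $e_1$ and $e_2$ their means in $\theta$, which does not change these integrals. Divide by $t^j$ and let $t\to0$. The $j$-th Taylor coefficients of $e_1$ and $e_2$ satisfy the hypothesis of Lemma \ref{fields}(b) on $\Gamma_0$, so they are constant in $\theta$. This completes the induction.
\end{proof}

\subsection{Approximation of a general reflection}\label{sapprox}
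Let $R$ be any reflection. For small $\delta>0$ choose a smooth $\chi$ with values in $[0,1]$ that equals $1$ on $\{r\ge2\delta\}$, is supported in $\{r\ge\delta\}$, and satisfies $|\nabla^j\chi|\le C_j\delta^{-j}$. The diffeomorphism $S$ preserves orientation, so $\partial S\ne0$. Put
\[
\nu=(1-\chi)\,\omega/\partial S\quad\text{in }D_-,\qquad \nu=0\quad\text{in }\overline{D_+}.
\]
By \eqref{flat}, $\nu=O(\delta^\infty)$ in every $C^j$, and its support lies in a fixed compact set.

Let $\mathcal C$ be convolution with $\frac1{2\pi}\cot\frac z2$, the fundamental solution of $\bar\partial$ on $\Z$. Solve $\gamma=\nu(1+\partial\mathcal C\gamma)$ by a Neumann series in H\"older spaces, and put $f=z+\mathcal C\gamma$. Then $\bar\partial f=\nu\,\partial f$, and $f-z=O(\delta^\infty)$ in every $C^j_b$. So $f$ is a smooth diffeomorphism of $\Z$, conformal in $D_+$.

Parametrize the graph of $f\circ R\circ f^{-1}$ by $p=f(\ell)$, $w=\overline{f(R(\ell))}$. Then
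\[
dp\wedge dw=\overline{f'(R)}\;df\wedge dS=\overline{f'(R)}\;\partial f\,(\omega-\nu\,\partial S)\,d\ell\wedge d\bar\ell .
\]
Thus $f\circ R\circ f^{-1}$ is a reflection of $f(\Gamma_0)$. In the labels $\ell$, its weight is
\[
\omega^\delta=\overline{f'(R)}\;\partial f\;\chi\,\omega .
\]
This is supported in $\{r\ge\delta\}$, and $\int r^{-j}|\omega^\delta-\omega|=O(\delta^\infty)$ for every $j$.

Solve the particle system with the weight $\omega^\delta$, the initial positions $(f(\ell),f(R(\ell)))$ and the original radii. Call the fields $u_\pm^\delta$, and let $\Gamma_t^\delta$ be the image of $f(\Gamma_0)$ under the flow of $u_+^\delta$. By Lemma \ref{picard}, the particles, fields and curves are within $O(\delta^\infty)$ of those of $R$ on $[0,T_0]$. For the fields and curves this includes all derivatives.

\begin{proof}[Proof of Theorem \ref{exact}(a)]
By Lemma \ref{balls}, each particle of $R$ stays on its own side of $\Gamma_t^R$, at distance at least $4r$. In particular, $(u_+,u_-)$ is a potential flow for $\Gamma_t^R$.

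In the approximate system, the particles that carry weight have $r\ge\delta$. For small $\delta$ they therefore stay on their own side of $\Gamma_t^\delta$, at distance at least $2r$, for all $t\le T$. So the cutoff affects neither their motion nor the field $u_\pm^\delta$ near the closure of its own side. Proposition \ref{separated} shows that $u_\pm^\delta$ satisfies \eqref{jump} on $\Gamma_t^\delta$. Letting $\delta\to0$, we get \eqref{jump} on $\Gamma_t^R$. This curve moves with $u_+$ by definition.
\end{proof}

The same approximation describes the short-time motion for every reflection.

\begin{lemma}\label{taylor}
Let $R$ be any reflection, and let $\ell=z-y_0n(z)$ with $y_0\ge0$ small. Let $Y$ be $y(p,t)$ or $-y(q,t)$, measured from $\Gamma_t^R$. With $\sigma$ and $\dot\sigma$ evaluated at $z\in\Gamma_0$,
\begin{equation}\label{expansion}
Y=y_0+\sigma t+\tfrac12\dot\sigma t^2+O\big(y_0^2+y_0t+|\sigma|t^2+t^3\big).
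\end{equation}
\end{lemma}
\begin{proof}
For each small $\delta$, Proposition \ref{separated} applies to $\Gamma_t^\delta$ on a short interval depending on $\delta$. So Lemma \ref{depth} applies to it at $t=0$, with a constant independent of $\delta$. Since $f(\Gamma_0)\to\Gamma_0$ in $C^\infty$, we may let $\delta\to0$. At $y_0=t=0$ we get $\partial_tY=\sigma$ and $\partial_t^2Y=\dot\sigma+O(|\sigma|)$. There we also have $Y=0$ and $\partial_{y_0}Y=1$, because on $\Gamma_0$ the differential of $R$ is the Euclidean reflection in the tangent line. Now apply Taylor's formula.
\end{proof}

\section{The analyticity forced by a solution}\label{sanal}
In this section $\Gamma_t$, $0\le t\le T$, is a solution and $\Gamma_0$ is nondegenerate. We decrease $T$ freely. Constants do not depend on it.

\subsection{The transport equation}
Extend $a$ to a smooth function on $\Z\times[0,T]$ with bounded derivatives. With $a\cdot\nabla=a\partial+\bar a\bar\partial$, consider the equation
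\begin{equation}\label{transport}
\partial_tS+a(S,t)\cdot\nabla S=b(p,t)
\end{equation}
for a function $S(p,t)$. Its characteristics are the solutions of $\dot p=a(w,t)$, $\dot w=b(p,t)$.

We still have to extend $b$. Take $\tilde S$ from Lemma \ref{borel}, and on $\overline{D_-(t)}$ put
\[
\mathcal E=\partial_t\tilde S+a(\tilde S,t)\cdot\nabla\tilde S-b .
\]
Differentiating $\tilde S=\bar z$ along the moving curve gives $\partial_t\tilde S+v\,\partial\tilde S=\bar v$ and $\tau\,\partial\tilde S=\bar\tau$. By \eqref{diag}, $a=v-i\sigma\tau$ and $b=\bar v-i\sigma\bar\tau$ there. Hence $\mathcal E=0$ on $\Gamma_t$. Also $\bar\partial\mathcal E$ is flat on $\Gamma_t$, since $\bar\partial\tilde S$ is flat and $a,b$ are holomorphic in $\mathcal W$. So $\mathcal E$ is flat on $\Gamma_t$. We may therefore extend $b$ smoothly by requiring that $\mathcal E=0$ in $D_+(t)$.

Along a characteristic put $\eta=w-\tilde S(p,t)$ and $y=y(p,t)$. Then
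\[
\dot\eta=-\mathcal E-\big(a(\tilde S+\eta,t)-a(\tilde S,t)\big)\cdot\nabla\tilde S .
\]
If the characteristic belongs to a solution $S$ with bounded gradient, we can also differentiate this equation for $\eta=S-\tilde S$. This gives
\begin{equation}\label{eta}
|\dot\eta|\le C\big(|\eta|+y_+^2\big),\qquad \Big|\frac d{dt}\nabla\eta\Big|\le C\big(|\eta|+|\nabla\eta|+y_+^2\big).
\end{equation}
At points where $(p,S)\in\mathcal W$, applying $\bar\partial$ to \eqref{transport} shows that $\omega=\bar\partial S$ satisfies
\begin{equation}\label{conserve}
\partial_t\omega+a(S,t)\cdot\nabla\omega+\omega\,\operatorname{div}\big(a(S,t)\big)=0 .
\end{equation}

For $s\in[0,T]$, let $S^s$ be the solution of \eqref{transport} that equals $\tilde S$ at time $s$. For small $T$ it exists on $\Z\times[0,T]$, and all derivatives of $S^s-p$ are bounded uniformly in $s$. Its characteristic maps are within $CT$ of the identity in $C^1$.

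\subsection{Pairs that return to the interface}
We say that a characteristic is \emph{out} at time $t$ if $y\le0$ at that time. We call it \emph{attached} if at some time it is out and $\eta=0$.

\begin{lemma}\label{consistent}
For small $T$, an attached characteristic has $\eta=0$ at every time at which it is out.
\end{lemma}
\begin{proof}
If the times at which it is out form an interval, this follows from \eqref{eta}. Suppose they do not. Then $|y|+|\eta|\le CT$ on $[0,T]$, so the characteristic stays within $CT$ of a point $(z,\bar z)$ with $z\in\Gamma_0$. By Lemma \ref{depth},
\[
\dot y=\sigma(z)+O(T),\qquad \ddot y=\dot\sigma(z)+O(|\sigma(z)|+T)\qquad\text{on }[0,T].
\]
The function $y$ has an interior local maximum, so $|\sigma(z)|\le CT$ and $\dot\sigma(z)\le CT$. Nondegeneracy then forces $\dot\sigma(z)\le-c<0$. Hence $y$ is strictly concave, and the characteristic is out exactly on a set $[0,t_1]\cup[t_2,T]$. On one of these two intervals $\eta=0$. We assume it is the first. The other case is the same with time reversed.

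The characteristic therefore belongs to $S^0$. Put $\eta=S^0-\tilde S$. Let $\Omega$ be the set of positions at time $T$ of those characteristics of $S^0$ that have $y<0$ at both times $0$ and $T$. It is the intersection of the regions above two graphs. So it is connected, and its closure contains our endpoint. We claim that at time $T$
\begin{equation}\label{beltrami}
|\bar\partial\eta|\le\tfrac12|\partial\eta|+C|\eta|\qquad\text{a.e. in }\Omega .
\end{equation}
Far above the interface $\eta=0$. So Theorem \ref{cited}(a) will give $\eta(\cdot,T)=0$ on $\overline\Omega$, which proves the lemma.

Since $\nabla\eta=0$ almost everywhere on $\{\eta=0\}$, it is enough to prove \eqref{beltrami} where $\eta(T)\ne0$. The characteristic through such a point is attached, and by \eqref{eta} it is not out at all times. So it is of the type just described. Let $t_*\in(t_1,t_2)$ be the time at which $y$ is largest.

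Choose $C_0$ so that $y>C_0|\eta|$ implies $(p,w)\in\mathcal W$. On $(t_1,t_*]$ the depth increases, so \eqref{eta} gives $|\eta|\le CTy^2<y/C_0$. Let $t_3\in(t_*,t_2]$ be the first time after $t_*$ at which $y=C_0|\eta|$.

By \eqref{eta}, $\nabla\eta=0$ at time $t_1$. Hence $\bar\partial S^0=\bar\partial\tilde S=0$ at that time. The pair lies in $\mathcal W$ on $(t_1,t_3)$, so \eqref{conserve} gives $\bar\partial S^0=0$ at time $t_3$ as well. Thus
\[
|\bar\partial\eta(t_3)|=|\bar\partial\tilde S|\le Cy(t_3)\le C|\eta(t_3)| .
\]
On $[t_3,T]$ the depth decreases, so $y_+\le C_0|\eta(t_3)|$. Now \eqref{eta} gives
\[
|\eta(T)-\eta(t_3)|\le CT|\eta(t_3)|,\qquad
|\nabla\eta(T)-\nabla\eta(t_3)|\le CT\big(|\eta(t_3)|+|\nabla\eta(t_3)|\big).
\]
These three inequalities imply $|\bar\partial\eta(T)|\le C|\eta(T)|+CT|\nabla\eta(T)|$. For small $T$ this gives \eqref{beltrami}.
\end{proof}

\subsection{The reflection of a solution}\label{sbuild}
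Let $O_s$ be the set of initial positions of those characteristics of $S^s$ that lie in $D_+(s)$ at time $s$. It is the region above a function $h_s$ with $\|h_s\|_{C^1}\le Cs$.

\begin{lemma}\label{glue}
We have $S^s(\cdot,0)=S^{s'}(\cdot,0)$ on $O_s\cap O_{s'}$.
\end{lemma}
\begin{proof}
The set $O_s\cap O_{s'}$ is connected. The subset where equality holds is relatively closed, and it contains all points far above the interface. At a point of this subset, the common characteristic has $y<0$ at both times $s$ and $s'$. So do the nearby characteristics of $S^s$. By Lemma \ref{consistent} they have $\eta=0$ at time $s'$, so they belong to $S^{s'}$. Hence the subset is also open.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}(b)]
The union $O=\bigcup_sO_s$ is the region above the Lipschitz function $\max_sh_s$. By Lemma \ref{glue}, the functions $S^s(\cdot,0)$ define a single function $S_*$ on $O$, with bounded derivatives of all orders. It equals $\tilde S(\cdot,0)$ on $O_0=D_+(0)$.

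By Theorem \ref{cited}(b), $S_*-\tilde S(\cdot,0)$ extends to a smooth function on $\Z$, which is flat on $\Gamma_0$. Multiply this function by a cutoff at scale $\delta$ that equals $1$ for $y\le\delta$ and $0$ for $y\ge2\delta$. Add the result to $\tilde S(\cdot,0)$, and call the sum $S_0$. For small $\delta$ it is $C^1$-close to $\tilde S(\cdot,0)$, hence a diffeomorphism. So $R=\overline{S_0}$ is a reflection of $\Gamma_0$.

Let $S$ solve \eqref{transport} with initial value $S_0$ on $[0,T']$. Take $T'\le\min(T,T_0)$ so small that for $s\le T'$ we have $h_s<\delta$, the map $S(\cdot,s)$ is a diffeomorphism, and the characteristics satisfy \eqref{near}.

On $O_s$ we have $S_0=S^s(\cdot,0)$. Hence $S(\cdot,s)=\tilde S(\cdot,s)$ on $\overline{D_+(s)}$. In particular, $S=\bar z$ on $\Gamma_s$ and $\bar\partial S$ is flat there. It follows that $\bar S(\cdot,s)$ maps $D_-(s)$ onto $D_+(s)$, so \eqref{conserve} holds throughout $D_-(s)$. Consequently $\omega$ vanishes on every arc of a characteristic in $D_-$ that begins or ends on the interface. In particular,
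\begin{equation}\label{holo}
S_0\text{ is holomorphic in }O_s\cap D_-(0)\quad\text{for every }s\le T' .
\end{equation}

So $L$ does not meet $\overline{O_s}$, and no particle with $\ell\in L$ ever lies on the interface. By \eqref{conserve}, $\bar S(\cdot,t)$ is a reflection of $\Gamma_t$, and its measure is the image of $\omega(\ell,0)\,d^2\ell$ under the characteristics. By Lemma \ref{fields}(c), the velocity of $\Gamma_t$ satisfies \eqref{field} with this measure. By Lemma \ref{balls}, we may replace $k$ by $k_r$ there.

Thus the characteristics with labels in $L$ solve the particle system. By uniqueness in Lemma \ref{picard}, they are the particles of $R$. The field $u_+$ of these particles agrees on $\Gamma_t$ with the fluid velocity. Therefore $\Gamma_t=\Gamma_t^R$, and $R$ is collision free on $[0,T']$.
\end{proof}

\section{The uniqueness}\label{suniq}
We prove Theorem \ref{main}(c). Apply Section \ref{sanal} to two solutions, with the same $\tilde S(\cdot,0)$ and a common $T'$. For $j=1,2$ we get a function $S_*^j$ on the set $O^j=\bigcup_{s\le T'}O_s^j$. The two functions agree on $D_+(0)$.

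Each component of $O^1\cap O^2\cap D_-(0)$ borders an arc of $\Gamma_0$. By \eqref{holo} both functions are holomorphic in this component, and both equal $\bar z$ on the arc. So they agree on $O^1\cap O^2$. They define one function with bounded derivatives on the Lipschitz domain $O^1\cup O^2$.

Use this function as $S_*$ in Section \ref{sbuild}. We get a single reflection $R$ such that both solutions equal $\Gamma_t^R$ for small $t$. \qed

\section{The threshold}\label{sthr}
\begin{proof}[Proof of Theorem \ref{main}(b)]
The label $z-h_t(z)n(z)$ has depth zero at time $t$. Lemma \ref{depth} and Taylor's formula give
\[
h_t(z)=-\sigma t-\tfrac12\dot\sigma t^2+O(|\sigma|t^2+t^3).
\]
By \eqref{holo}, $\bar z$ continues to height $\max_{t\le T'}h_t$.

This height is positive at a point where $\sigma<0$ and at a destabilizing point. Near such a point, let $F$ map a lower half disc conformally onto a one-sided neighborhood in $D_-$. By the Kellogg--Warschawski theorem, $F$ is smooth with $F'\ne0$ up to the diameter. The function $\overline{S_0(F(\bar\zeta))}$ continues $F$ across the diameter, so $\Gamma_0$ is analytic there.

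Near a stabilizing point, take $t=\sigma_-/\dot\sigma$. Then $h_t=\frac{\sigma_-^2}{2\dot\sigma}\,(1+O(\sigma_-))$. This gives $(H_\lambda)$ for every $\lambda<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $Z$ be the compact set of stabilizing points. Let $U$ be the neighborhood in $(H_\lambda)$, chosen so that $\dot\sigma\ge c>0$ on it. Take $\chi_1\in C_c^\infty(U;[0,1])$ equal to $1$ near $Z$. Take a smooth $\chi_2\ge0$ that is positive on $\{\sigma\le0,\ \chi_1\le\frac12\}$ and supported in the analytic part of $\{\chi_1<\frac34\}$. For small $\delta>0$ put
\[
h=\Big(\delta\chi_2-\frac{\chi_1\sigma}{\sqrt{2\dot\sigma}}\Big)_+^2 .
\]
Then $h=\sigma_-^2/(2\dot\sigma)$ near $Z$, and $h>0$ on $\{\sigma\le0\}\setminus Z$. By $(H_\lambda)$, $\bar z$ has a continuation $S_*$ to height $\lambda h$ over all of $\Gamma_0$.

Fix $1<\lambda_1<\lambda_2<\lambda$. Take a cutoff $\chi$ that equals $1$ on $[0,\lambda_1]$ and $0$ on $[\lambda_2,\infty)$. By Lemma \ref{horn}, the function $\chi(y/h)(S_*-\tilde S)$, extended by zero, is smooth on $\overline{D_-}$ and flat on $\Gamma_0$. For small $\delta_1$,
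\[
S=\tilde S+\chi(y/\delta_1)\,\chi(y/h)\,(S_*-\tilde S)
\]
is therefore $C^1$-close to $\tilde S$, and $R=\bar S$ is a reflection. Every $\ell=z-y_0n(z)$ in $L$ with $y_0<\delta_1$ satisfies $y_0>0$ and $y_0\ge\lambda_1h(z)$.

We check that $R$ is collision free for a short time. Particles whose initial depth is bounded below need a definite time to reach the curve. So we may assume that $y_0$ and $t$ are as small as we like, and use \eqref{expansion}.

If $z$ is near $Z$, then
\[
\sigma_-t\le\sqrt{2\dot\sigma y_0/\lambda_1}\;t\le\lambda_1^{-1/2}\big(y_0+\tfrac12\dot\sigma t^2\big).
\]
Hence
\[
Y\ge\big(1-\lambda_1^{-1/2}\big)\big(y_0+\tfrac12\dot\sigma t^2\big)-C\big(y_0+t+|\sigma|\big)\big(y_0+t^2\big),
\]
which is positive for $z$ in a small neighborhood $U'$ of $Z$. By compactness, every $z\notin U'$ has $h(z)\ge c'$ or $\sigma(z)\ge c'$, for some $c'>0$. In the first case there are no labels with small $y_0$. In the second, $Y\ge\frac12(y_0+c't)>0$. Theorem \ref{exact}(a) now gives the solution.
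\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
Reversing time changes the signs of $\kappa$, $v$ and $\sigma$, and preserves $\dot\sigma$. Apply Theorem \ref{main} in both directions of time. The two solutions join smoothly: written as normal graphs over $\Gamma_0$, they have all their time derivatives at $t=0$ determined by the equation.
\end{proof}

\begin{rem}
Both sides of the threshold occur. Let $A=0$. Let $z^0(\theta)$ be an analytic nondegenerate interface with unit speed, nonzero curvature and a stabilizing point at $\theta=0$. Let $y=\beta\theta^2$ be its critical parabola. Put $\theta_j=\pm j^{-1}+i\lambda\beta j^{-2}$, with the sign of the unstable side, and
\[
z(\theta)=z^0(\theta)+\varepsilon\sin^3\theta\sum_{j\ge1}e^{-j}\cot\frac{\theta-\theta_j}2 .
\]
This curve is smooth, and it is analytic except at $\theta=0$. The continuation of $\bar z$ has poles at the points $z(\bar\theta_j)$ for large $j$. For fixed $\lambda\ne1$ and small $\varepsilon\ne0$, the curve launches a solution if $\lambda>1$ and none if $\lambda<1$.
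\end{rem}

\section{Using the pairs to construct global bubbles}\label{sbub}
We prove Theorem \ref{bubble}. Now $\Gamma$ is oriented clockwise, $k(z)=z^{-2}$, and potential flows satisfy $u_+=O(|z|^{-2})$. We use no cutoff in the kernel.

\subsection{The equation in the plane}
Cut $\varphi$ off to get a smooth function $\tilde\varphi$ on the sphere that equals $\varphi$ near $\mathcal U\cup\{\infty\}$. Then $K=\supp\bar\partial\tilde\varphi$ is a compact subset of $\mathbb C\setminus\mathcal U$. For small $\varepsilon$, the map $F=\zeta+\varepsilon\tilde\varphi$ is a diffeomorphism of $\mathbb C$. Define $R$ by
\[
R\big(F(1/\bar\zeta)\big)=F(\zeta),\qquad|\zeta|\ge1 .
\]
The function $S=\bar R$ has a simple pole at $F(0)$, with residue $M=F'(0)=1+O(\varepsilon)$. Away from the pole, $\omega$ is supported on the labels with $\zeta\in K$, and its measure $m$ has total variation $O(\varepsilon)$. Put $o(t)=F(0)-i\kappa t$.

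We use the forms for which $\alpha_1/w$ and $\alpha_2$ are holomorphic at $w=\infty$. This class contains $\alpha_z^\pm$ and is preserved by $\mathcal L$. Let $\gamma_\alpha(p)$ be the coefficient of $1/w$ in $\alpha_2$, and put
\[
\mathcal R_t(\alpha)=M\,c_\alpha(o(t),\infty)+\gamma_\alpha(o(t)).
\]
Substituting $w=M/(p-o(0))+O(1)$ shows that the restriction of $\alpha$ to the graph of $S$ has residue $-\mathcal R_0(\alpha)$ at the pole. So Lemma \ref{stokes} holds once we replace $\Q_t$ by $\Q_t-2\pi i\,\mathcal R_t$.

We have $a=-i\kappa+O(w^{-2})$, and the coefficient of $1/w$ in $c_\alpha$ is $\partial_p\gamma_\alpha$. Therefore $\frac d{dt}\mathcal R_t(\alpha)=\mathcal R_t(\mathcal L\alpha)$, and \eqref{kelvin} is unchanged.

Finally, $\mathcal R_t(\alpha_z^+)=-i\kappa M(z-o)^{-2}$ and $\mathcal R_t(\alpha_z^-)=i\kappa$. So Lemma \ref{fields} holds with \eqref{field} replaced by
\begin{equation}\label{planefield}
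\overline{u_+(z)}=-\frac{i\kappa M}{(z-o)^2}-\frac1\pi\int\frac{Au_+(q)+i\kappa}{(z-p)^2}\,dm,\qquad
\overline{u_-(z)}=i\kappa-\frac1\pi\int\frac{Au_-(p)+i\kappa}{(z-q)^2}\,d\bar m .
\end{equation}
The proof of Proposition \ref{separated} used only these facts. Hence the proposition holds for \eqref{ode}, \eqref{planefield}, provided that also $o(t)\in D_-(t)$.

\subsection{Global estimates}
Put $\beta=(1-A)\kappa>0$, $P=p-o$ and $Q=q-o$. For $\varepsilon=0$ the solution is
\[
Q^0=\zeta+i\beta t,\qquad P^0=1/\overline{Q^0},\qquad\zeta\in K .
\]
Since $K$ is compact and disjoint from $\mathcal U$, there are $\delta,c>0$ such that for all $t\ge0$
\[
|P^0|\le1-3\delta,\qquad |Q^0|\ge1+3\delta,\qquad|Q^0|\ge c(1+t).
\]

Suppose that $|P-P^0|\le\delta$ and $|Q-Q^0|\le\delta$ on some initial time interval. There each $p$ is at distance at least $c'(1+t)$ from each $q$. So \eqref{planefield} is uniquely solvable by a Neumann series, and
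\[
\dot Q=i\beta+O\big(\varepsilon(1+t)^{-2}\big),\qquad \dot P=i\beta\,\bar Q^{-2}+O\big(\varepsilon(1+t)^{-2}\big).
\]
Integrating the first equation and then the second gives $|Q-Q^0|+|P-P^0|\le C\varepsilon$. For small $\varepsilon$ the particles therefore exist for all time and obey these bounds. Moreover, $P$ converges uniformly as $t\to\infty$.

Put $\xi=z-o(t)$ and $G=W_+/(i\kappa)$, normalized to vanish at infinity. By \eqref{planefield},
\begin{align*}
G&=1/\xi+O(\varepsilon)&&\text{for }|\xi|\ge1-\delta,\\
W_-&=i\kappa\xi+\text{const}+O\big(\varepsilon(1+t)^{-2}\big)&&\text{for }|\xi|\le1+\delta .
\end{align*}
As long as $\Gamma_t$ stays in the annulus $||\xi|-1|<\delta$, it is a solution by Proposition \ref{separated}. So $E_+$ is constant on it. With $B=i\kappa(G-\bar\xi)$, formula \eqref{JE} gives
\[
E_+=B-A\bar B+\text{const}+O\big(\varepsilon(1+t)^{-2}\big).
\]
Since $|A|<1$, there is a number $\xi_0(t)$ such that
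\begin{equation}\label{shape}
\overline{\xi-\xi_0(t)}=G+O\big(\varepsilon(1+t)^{-2}\big)\qquad\text{on }\Gamma_t .
\end{equation}
Multiplying by $\xi$ gives $|\xi|^2-1=\overline{\xi_0}\,\xi+O(\varepsilon)$. The curve winds around $\xi=0$, so the imaginary part of this relation gives $\xi_0=O(\varepsilon)$. The real part then gives $|\xi|=1+O(\varepsilon)$. Hence $\Gamma_t$ never leaves the annulus, and the solution is global.

Since $P$ converges and $u_+(q)\to0$, the function $G$ converges uniformly on $|\xi|\ge1-\delta$ to a limit $G_\infty(\xi)=1/\xi+O(\varepsilon)$. The function $(\xi-\xi_0(t))G$ is bounded and holomorphic in $D_+(t)$. By \eqref{shape} and the maximum principle, its imaginary part tends to zero. So for any limit point $\xi_*$ of $\xi_0(t)$, the function $(\xi-\xi_*)G_\infty$ is a real constant $\varrho^2=1+O(\varepsilon)$. This identifies $\xi_*$ as the pole of $G_\infty$, so $\xi_0(t)\to\xi_*$. By \eqref{shape}, $|\xi-\xi_*|\to\varrho$ uniformly on $\Gamma_t$. Since $\Gamma_t$ winds around $\xi_*$, the theorem follows. \qed

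\begin{rem}
On the unit circle $\sigma=\beta\sin\theta$, and both turnover points are stabilizing, with $\dot\sigma=\beta^2$. Near $\theta=0$ the critical height is $\theta^2/2$ to leading order. This is the gap between the circle and its vertical tangent. So the horn of Theorem \ref{main} is the tip of the part of $\mathcal U$ outside the disc.
\end{rem}

\section{Appendix}
\begin{lemma}\label{borel}
Let $\Gamma_t$ be a smooth family of interfaces. For small $t$ there is a smooth family of diffeomorphisms $\tilde S(\cdot,t)$ of $\Z$ such that $\tilde S=\bar z$ on $\Gamma_t$, $\bar\partial\tilde S$ is flat on $\Gamma_t$, and $\tilde S-z$ is constant near each end. In particular, the conjugate of $\tilde S$ restricts to a reflection of $\Gamma_t$. The map $\tilde S(\cdot,0)$ can be chosen to depend only on $\Gamma_0$.
\end{lemma}
\begin{proof}
Parametrize $\Gamma_t$ by $z(\theta,t)$. By Borel's lemma, $z(\cdot,0)$ extends to a neighborhood of the real circle with $\bar\partial$ flat on that circle. On a thin annulus the extension is an orientation-preserving embedding. By isotopy extension, it agrees near the circle with a diffeomorphism $F_0$ of $\Z$ that is the identity near the ends. Add to $F_0$ a compactly supported extension of $z(\cdot,t)-z(\cdot,0)$ of the same kind, smooth in $t$ and zero at $t=0$. For small $t$ the sum $F_t$ is a diffeomorphism. Put $\tilde S(F_t(\zeta),t)=\overline{F_t(\bar\zeta)}$.
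\end{proof}

\begin{lemma}\label{horn}
Let $h=\gamma_+^2$, with $\gamma$ smooth on $\Gamma_0$. Let $S_*$ continue $\bar z$ to height $\lambda h$ within a tubular neighborhood of $\Gamma_0$, and let $\lambda'<\lambda$. Then for all $j$ and $N$,
\[
|\nabla^j(S_*-\tilde S)|\le C_{j,N}\,h^N\qquad\text{on }\{0<y\le\lambda'h\}.
\]
\end{lemma}
\begin{proof}
Where $h>0$, the function $S_*$ is smooth up to $\Gamma_0$ by boundary regularity. So only points $z_0$ with small $h_0=h(z_0)>0$ matter. Within distance $2h_0$ of $z_0$ we have $h=h_0(1+O(\sqrt{h_0}))$.

Magnify by $1/h_0$ around $z_0$, and fix $\lambda''\in(\lambda',\lambda)$. The horn then contains a curvilinear rectangle that converges smoothly to $(-1,1)\times(0,\lambda'')$ as $h_0\to0$. The Taylor polynomial $P_N$ of degree $N$ of $\tilde S$ at $z_0$ is holomorphic. In the magnified variables, $\tilde S-P_N=O(h_0^N)$ with all derivatives.

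So $S_*-P_N$ is holomorphic and bounded in the rectangle, and it is $O(h_0^N)$ on the base with all tangential derivatives. By the two-constants theorem it is $O(h_0^{\vartheta N})$ on a slightly smaller rectangle, where $\vartheta>0$ does not depend on $N$ or $z_0$. Boundary Schauder estimates give the same bound for its derivatives. Undoing the magnification costs a factor $h_0^{-j}$, and $N$ is arbitrary.
\end{proof}

We also used the following two classical results.

\begin{theorem}\label{cited}
\begin{itemize}
\item[(a)] \emph{(Bers and Nirenberg \cite{BN})} Let $\eta$ be a $C^1$ function on a connected open subset of $\mathbb C$ or $\Z$. Suppose that $|\bar\partial\eta|\le k_0|\partial\eta|+C|\eta|$ almost everywhere, with $k_0<1$. Then either $\eta\equiv0$ or the zeros of $\eta$ are isolated.
\item[(b)] \emph{(Stein \cite[Chapter VI]{St})} A function with bounded derivatives of all orders on a domain with compact Lipschitz boundary extends to a $C^\infty$ function on the whole space.
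\end{itemize}
\end{theorem}

\end{document}
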